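\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HS}{\mathrm{HS}}
\let\epsilon\varepsilon

\begin{document}

\title[The diameter of the alternating group]{A nearly polynomial bound for the diameter of the alternating group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Babai's conjecture predicts that every connected Cayley graph of $A_n$ has diameter $n^{O(1)}$. Helfgott and Seress proved the bound $n^{O((\log n)^3\log\log n)}$. We prove the bound $n^{O((\log\log n)^2)}$, and deduce the same bound for every transitive permutation group of degree $n$.
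\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$, let $\diam(G)$ be the largest diameter of a connected undirected Cayley graph of $G$. Helfgott and Seress \cite{HS} proved the following.

\begin{thm}\label{thm:HS}
We have $\diam(A_n)\le n^{O((\log n)^3\log\log n)}$.
\end{thm}

This replaced the bound $\exp((1+o(1))\sqrt{n\log n})$ of Babai and Seress \cite{BS88}. It is the strongest published result (see \cite{EMST}) on the alternating case of Babai's conjecture \cite{BS92}.

\begin{conj}\label{conj:Babai}
Every non-abelian finite simple group $G$ satisfies $\diam(G)\le(\log|G|)^{O(1)}$.
\end{conj}

In bounded rank the conjecture follows from the Product Theorem \cite{He,BGT11,PS}, which fails in unbounded rank. Gill, Lifshitz, Pyber and Szab\'o \cite{GLPS} found a substitute, the Skew Product Theorem, in which a set is multiplied by its conjugates. Their work and that of Lifshitz \cite{Lif} show that $G$ is a product of $O(\log|G|/\log|A|)$ conjugates of any subset $A$ with $|A|\ge2$.

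The conjugating elements in those papers range over the whole group, whereas Conjecture \ref{conj:Babai} allows only short words in the generators. We show that in $A_n$ short words can be made to imitate a random conjugating element well enough to give the following.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that for all $n\ge5$,
\[
\diam(A_n),\ \diam(S_n)\le n^{C(\log\log n)^2}.
\]
\end{thm}

A reduction theorem of Eberhard, Maini, Sabatini and Tracey \cite{EMST} carries this over to other permutation groups.

\begin{cor}\label{cor:transitive}
Every transitive permutation group of degree $n\ge5$ has diameter at most $n^{O((\log\log n)^2)}$.
\end{cor}

Theorem \ref{thm:main} does not settle Conjecture \ref{conj:Babai} for $A_n$, which asks for a constant exponent. Polynomial bounds are known for random generators (see \cite{HSZ}), and for generating sets containing an element with many fixed points \cite{BBS,BGHHSS}.

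\subsection{Growth and fixed points}

From now on $n$ exceeds a suitable absolute constant, $\ell=\log\log n$ and $G=A_n$. The letters $c,C$ denote positive absolute constants, which may change from line to line. We fix a symmetric generating set $S\ni1$ of $G$ and put $B_r=S^{\lfloor r\rfloor}$. The pointwise stabilizer in $G$ of a set or tuple $\Phi$ is denoted by $U_\Phi$.

The proof has three parts. The first provides some initial growth.

\begin{thm}\label{thm:growth}
If $r\ge n^{\ell^2}$, then $\log|B_r|\ge c\,\ell^3\log^2n$.
\end{thm}

The second finds short words with many fixed points.

\begin{defn}\label{defn:rich}
A radius $r$ is \emph{rich} if one of the following holds.
\begin{enumerate}[(a)]
\item Some nonidentity element of $B_r$ fixes at least $n^{2/3}$ points.
\item There are $\Phi\subseteq[n]$ and a positive integer $s\le\ell^{3/2}$ such that $|\Phi|^s\ge n^6$ and $|B_r\cap U_\Phi|>n^s$.
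\end{enumerate}
\end{defn}

This part is inductive, so we put
\[
\Theta(x)=\max_{5\le a\le x}\frac{\log\diam(A_a)}{\log a}.
\]

\begin{thm}\label{thm:rich}
For a suitable absolute constant $C$, the radius
\[
R=n^{C\ell^2+\frac23\Theta(n^{2/3})+7\Theta(\log^2n)}
\]
is rich.
\end{thm}

The third part shows that these fixed points suffice.

\begin{thm}\label{thm:filling}
If $r$ is rich, then $B_{rn^{C\ell^2}}=G$.
\end{thm}

\subsection{Method}

The proof of Theorem \ref{thm:growth} is analytic, that of Theorem \ref{thm:rich} is group theoretic, and that of Theorem \ref{thm:filling} is probabilistic. Of the three, only Theorem \ref{thm:rich} depends on the classification of finite simple groups.

\subsection*{Almost harmonic cocycles}

Theorem \ref{thm:growth} belongs to the approach to Gromov's theorem developed by Kleiner \cite{Kl}, Shalom and Tao \cite{ST} and Ozawa \cite{Oz}. The bounds of \cite{ST} are too weak for our purpose, so we give a direct proof. It uses Ozawa's averaged covariance operator, an entropy estimate of the kind in \cite{BDKY}, a determinant argument as in \cite{Li,Kl}, and Gleason's convolution argument as in \cite{BGT12}.

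\subsection*{Involutions}

If a large radius is not rich, then short words have order at most $n^{14}$, so taking powers produces short involutions. If such an involution has a large centralizer, we apply induction to the action of the centralizer on the fixed points of the involution. Otherwise the counting argument of Brauer and Fowler \cite{BF} gives an element with very few conjugates by short words. From this element we build a large pointwise stabilizer.

\subsection*{Conjugating by short words}

The generalized Frobenius formula of \cite{GLPS} bounds the effect of a set $A$ in terms of character values on $A^{-1}A$, after averaging over a uniformly random element $\sigma$. We need such a bound on $j$-tuples when $\sigma$ is uniform only on $m$-tuples, with $m<j$. If $A$ is large, then Cauchy--Schwarz lets us restrict to elements of $A^{-1}A$ that fix all but a few coordinates of the tuple. For these elements, uniformity on $m$-tuples is enough (Lemma \ref{lem:amplify}). Thus size produces uniformity.

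Conversely, counting conjugates shows that transitivity on $m$-tuples produces substantially more than $n^m$ elements (Lemma \ref{lem:gain}). This is a counting version of the conjugation argument in \cite{HS}. We alternate the two steps.

\subsection{Open problems}

The factor $\ell^2$ is lost in several places, but Theorem \ref{thm:filling} suggests the following intermediate goal.

\begin{question}
Suppose that $S$ contains a nonidentity element with at least $n^{2/3}$ fixed points. Is the diameter of the corresponding Cayley graph $n^{O(1)}$?
\end{question}

\subsection{Structure of the paper}

Section \ref{sec:prelim} lists the results we quote and reduces Theorem \ref{thm:main} to Theorems \ref{thm:growth}, \ref{thm:rich} and \ref{thm:filling}. These are proved in Sections \ref{sec:growth}, \ref{sec:rich} and \ref{sec:filling} respectively.

\section{Preliminaries}\label{sec:prelim}

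\subsection{Results from the literature}

\begin{thm}[\cite{BGHHSS}]\label{thm:support}
If a generating set of $A_n$ contains a nonidentity element fixing at least $2n/5$ points, then its Cayley graph has diameter at most $n^C$.
\end{thm}

\begin{thm}[\cite{EMST,HMPQ}]\label{thm:EMST}
Let $H$ be a transitive group of degree at most $n$ with no alternating composition factor of degree greater than $a\ge5$. Then $\diam(H)\le n^{C\ell^2+7\Theta(a)}$.
\end{thm}

Indeed, \cite[Corollary 1.5]{EMST} gives $\diam(H)\le Cn^{32+7\theta_1}$. Here $\theta_1$ is the maximum of $1$ and the ratios $\log\diam(T)/\log\mu(T)$, where $T$ runs over the non-abelian composition factors of $H$ and $\mu(T)\le n$ is the minimal permutation degree of $T$. For non-alternating $T$ the ratio is $O(\ell^2)$ by \cite{HMPQ}, as in \cite[Corollary 1.6]{EMST}.

\begin{thm}[Pyber \cite{Py97}]\label{thm:Pyber}
Every finite group $H$ has an abelian subgroup of order at least $\exp(c\sqrt{\log|H|})$.
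\end{thm}

\begin{thm}[Roichman \cite{Ro}]\label{thm:Roichman}
There are constants $c>0$ and $0<q<1$ such that for $N\ge5$, every partition $\lambda$ of $N$ and every $h\in S_N$ moving $s$ points,
\[
|\chi_\lambda(h)|\le\chi_\lambda(1)\max(q,\lambda_1/N,\lambda_1'/N)^{cs}.
\]
\end{thm}

The next fact is a special case of \cite[Theorem 5.2B]{DM}.

\begin{fact}\label{fact:index}
For large $j$, a subgroup of $S_j$ of order at least $0.9^jj!$ has an orbit of length at least $j/2$ on which it induces the alternating or symmetric group.
\end{fact}

A function on the $M$-subsets $\Delta$ of an $N$-set has \emph{degree at most $i$} if it is a linear combination of the indicators $1[I\subseteq\Delta]$ with $|I|\le i$.

\begin{fact}\label{fact:Johnson}
Let $j\le M\le N$, let $f$ be a function on $j$-subsets, and let $F(\Delta)$ be the average of $f$ over the $j$-subsets of the $M$-set $\Delta$. Let $F_1$ be the component of $F$ orthogonal to the functions of degree at most $i$. Then $\E F_1^2\le(j/M)^i\,\E f^2$.
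\end{fact}

\begin{proof}
Both permutation modules are multiplicity free. The constituent of degree exactly $e$ is generated by $\prod_{a=1}^e(1[p_a\in\cdot\,]-1[q_a\in\cdot\,])$, where the $2e$ points $p_a,q_a$ are distinct. Averaging multiplies this expression by $\binom je/\binom Me$. Its mean square on $M$-sets is $\binom Me\binom{N-M}e$ times a factor independent of $M$. So averaging multiplies mean squares on this constituent by $\binom je\binom{N-M}e/\big(\binom Me\binom{N-j}e\big)\le(j/M)^e$.
\end{proof}

We also use the orbit--stabilizer inequalities for sets. For any action of $G$, any point $x$ and any $Y\subseteq B_r$,
\begin{equation}\label{eq:OS}
|Y|\le|Yx|\,|B_{2r}\cap G_x|,\qquad |Yx|\,|B_{r'}\cap G_x|\le|B_{r+r'}|.
\end{equation}

\subsection{Uniformity on tuples}

For $m\le n-2$ let $X_m$ be the set of $m$-tuples of distinct points. A set $A\subseteq G$ is \emph{$m$-transitive} if $Ax=X_m$ for all $x\in X_m$. A probability measure $\mu$ on $G$ acts on functions by $\mu f(x)=\E_{g\sim\mu}f(g^{-1}x)$. Let $\lambda_m(\mu)$ be its operator norm on the mean zero functions in $L^2(X_m)$. This is nondecreasing in $m$ and submultiplicative under convolution.

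\begin{defn}
A measure $\mu$ is \emph{$m$-uniform} if it is symmetric and $\lambda_m(\mu)\le n^{-100m}$. We write $\rho(m)$ for the least $r$ such that $B_r$ supports an $m$-uniform measure.
\end{defn}

If $\mu$ is $m$-uniform and $x,x'\in X_m$, then $\Pr_{g\sim\mu}[gx=x']$ equals $1/|X_m|$ up to relative error $n^{-99m}$. In particular $B_{\rho(m)}$ is $m$-transitive. Convolving a measure with its reflection and taking powers shows that
\begin{equation}\label{eq:power}
\rho(m)\le 2r\Big\lceil\frac{50m\log n}{\kappa}\Big\rceil
\quad\text{if $B_r$ supports some $\mu$ with $\lambda_m(\mu)\le e^{-\kappa}$.}
\end{equation}
The set $S$ has a symmetric generating subset of size at most $n^2$. The corresponding lazy walk on $X_m$ is connected, so its spectral gap is at least $n^{-Cm}$. Hence
\begin{equation}\label{eq:brute}
\rho(m)\le n^{Cm}.
\end{equation}

\begin{lem}\label{lem:Folner}
If $B_r$ is $m$-transitive and $|B_{tr}|\le e^{t/10}$ for an integer $t\ge1$, then $\rho(m)\le Ctrm\log n$.
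\end{lem}

\begin{proof}
Put $A=B_r$. Choose $i<t$ with $|A^{i+1}|\le e^{1/10}|A^i|$, and let $\mu$ be uniform on $A^i$. Then $\|\mu g-\mu\|_1\le1/4$ for all $g\in A$. By transitivity, any two rows of the transition matrix of $\mu$ on $X_m$ are at $\ell^1$-distance at most $1/4$. So its eigenvalues on mean zero functions have modulus at most $1/8$. The matrix is symmetric, so $\lambda_m(\mu)\le1/8$ and \eqref{eq:power} applies.
\end{proof}

\subsection{Reducing to Theorems \ref{thm:rich} and \ref{thm:filling}}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:transitive}]
Theorems \ref{thm:rich} and \ref{thm:filling} give an absolute constant $C_1$ such that, for large $n$,
\[
\frac{\log\diam(A_n)}{\log n}\le C_1\ell^2+\tfrac23\Theta(n^{2/3})+7\Theta(\log^2n).
\]
Choose $n_0$ so that for $n\ge n_0$ this holds and $7(\log\log(\log^2n))^2\le\ell^2/6$. Choose $K\ge6C_1$ so that $\Theta(a)\le K(\log\log a)^2$ for $5\le a\le n_0$. By induction the right hand side is at most $(C_1+\frac23K+\frac16K)\ell^2\le K\ell^2$ for all $n\ge n_0$. This proves the bound for $A_n$.

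Schreier's lemma gives $\diam(S_n)\le3\diam(A_n)+1$. The corollary is Theorem \ref{thm:EMST} with $a=n$.
\end{proof}

\section{Growth for small sets}\label{sec:growth}

Put $L=\lceil\log^3n\rceil$. Theorem \ref{thm:growth} comes from the following statement.

\begin{prop}\label{prop:growth}
Let $A\ni1$ be a symmetric generating set of $G$, and let $k\ge n$ be an integer with $|A^k|<2^L$. Put $d=\log|A^k|/\log k$. Then $\log|A|\le C\ell d^2$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:growth} given Proposition \ref{prop:growth}]
Put $k_i=n^{2^i}$, and choose $I$ with $\ell^2/2<2^I\le\ell^2$. We may assume that $|B_{k_I}|<2^L$. Let $\kappa_i=\ell\log|B_{k_i}|/\log^2k_i$. For $i<I$, the proposition with $A=B_{k_i}$ and $k=k_i$ gives $C'\kappa_i\le(C'\kappa_{i+1})^2$, where $C'\ge1$ is absolute. As $|B_n|\ge n$, we have $\kappa_0\ge1/\log n$. Therefore $C'\kappa_I\ge(\log n)^{-2^{-I}}\ge1/2$, which is the required bound.
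\end{proof}

For the rest of the section $A,k,d$ are as in the proposition. Since $A^k\ne G$, we have $|A^k|>k$, and so $1\le d\le L$. Put $T=\lfloor k^{1/8}\rfloor$, which exceeds any fixed power of $L$. The group $G$ acts on $\R[G]$ by left multiplication. In this section norms are taken with respect to counting measure.

\subsection{Enlarging the generating set}

\begin{lem}\label{lem:enlarge}
There are a symmetric set $\Sigma\ni1$ with $|\Sigma|\le L^2$, a nonempty set $X\subseteq\Sigma^{6L}$ and a vector $\xi\in\R[G]$ such that, writing $\beta(g)=g\xi-\xi$, the following hold.
\begin{enumerate}[(i)]
\item $A\subseteq\Sigma^{2L}$ and $\Sigma^T\subseteq A^k$.
\item $\sum_{s\in\Sigma}\|\beta(s)\|^2\le2$ and $\|\sum_{s\in\Sigma}\beta(s)\|\le T^{-2}$.
\item If $g\in G$ and $\|\beta(g)\|\le1/L$, then $|gX\triangle X|\le|X|/4$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with the doubling argument of Babai and Szemer\'edi \cite{BSz}. Starting from $Z=\{1\}$, replace $Z$ by $Z\cup aZ$ as long as some $a\in A$ has $aZ\cap Z=\emptyset$. This stops in fewer than $L$ steps, with $A\subseteq ZZ^{-1}$. Let $\Sigma_0$ consist of $1$, the chosen elements and their inverses. Then $A\subseteq\Sigma_0^{2L}$.

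Choose $r<k/2$ with $|A^{r+1}|\le(1+4L/k)|A^r|$, and let $\xi_0$ be the positive multiple of $1_{A^r}$ of norm $k^{3/8}$. Then $\|a\xi_0-\xi_0\|^2\le8Lk^{-1/4}$ for $a\in A$. For a symmetric set $\Sigma$ put
\[
J(\Sigma)=\min_\xi\Big(\sum_{s\in\Sigma}\|s\xi-\xi\|^2+k^{-1/2}\|\xi-\xi_0\|^2\Big),
\]
so that $J(\Sigma_0)\le1$.

Suppose that $J(\Sigma)\le2$, and let $\xi$ be the minimizer. Then $\|\xi-\xi_0\|\le\sqrt2k^{1/4}$. Minimality gives $2\sum_s\beta(s)=k^{-1/2}(\xi-\xi_0)$, so (ii) holds. Every $g\in\Sigma^T$ satisfies
\[
\|g\xi_0-\xi_0\|\le\sqrt2\,T+2\sqrt2k^{1/4}<\|\xi_0\|.
\]
Hence $gA^r$ meets $A^r$, and so $\Sigma^T\subseteq A^k$.

Now start with $\Sigma=\Sigma_0$ and $X=\{1\}$. Whenever some $g$ violates (iii), add $g^{\pm1}$ to $\Sigma$, replace $X$ by $X\cup gX$, and pass to the new minimizer. Each step increases $J$ by at most $2L^{-2}$ and multiplies $|X|$ by at least $9/8$. After $6L$ steps we would still have $J\le2$, so $X\subseteq\Sigma^{6L}\subseteq A^k$, although $|X|>2^L$. Thus the process stops earlier.
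\end{proof}

\subsection{An almost invariant subspace of small dimension}

\begin{lem}\label{lem:linear}
Let $\eta=L^{-8}$. There is an orthogonal projection $P$ on $\R[G]$ of rank at most $Cd$ such that $\|sP-Ps\|\le\eta$ and $\|(1-P)\beta(s)\|\le\eta$ for all $s\in\Sigma$.
\end{lem}

\begin{proof}
Let $\mu$ be the average of the point mass at $1$ and the uniform measure on $\Sigma$. Let $Y_t=s_1\cdots s_t$ be the $\mu$-random walk, and let $p_t$ be its law. Put $\theta=L^{-20}$ and define
\begin{gather*}
Qu=\sum_s\mu(s)\langle u,\beta(s)\rangle\beta(s),\qquad
\mathcal TZ=\sum_s\mu(s)sZs^{-1},\\
M_t=\frac1t\sum_{i=0}^{t-1}\mathcal T^iQ,\qquad R_t=M_t+\theta I.
\end{gather*}
The operators $\mathcal T^iQ$ and $M_t$ are positive semidefinite, with trace at most $1$. For the Hilbert--Schmidt inner product, $\mathcal T$ is self-adjoint with spectrum in $[0,1]$. Since $(1-\mathcal T)M_t=(Q-\mathcal T^tQ)/t$, we have
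\begin{equation}\label{eq:inv}
\E\|Y_iM_t-M_tY_i\|_\HS^2=2\langle(1-\mathcal T^i)M_t,M_t\rangle\le2i/t.
\end{equation}
From now on $\theta^{-6}\le t<T$. Taking $i=1$ gives
\begin{equation}\label{eq:inv1}
\|sM_t-M_ts\|_\HS\le2L\theta^3\qquad(s\in\Sigma),
\end{equation}
and in particular $sR_ts^{-1}\le2R_t$.

\emph{Step 1: an entropy bound.}
Let $\delta_t=H(p_{t+1})-H(p_t)$, where $H$ is Shannon entropy. This is the $\mu$-average of the relative entropies of $sp_t$ with respect to $p_{t+1}$. So it is at least $\sum_s\mu(s)\|s\sqrt{p_t}-\sqrt{p_{t+1}}\|^2$. Put $h_t(s)=\|s\sqrt{p_t}-\sqrt{p_t}\|$. As $\mu(1)\ge1/2$, we get $\sum_s\mu(s)h_t(s)^2\le6\delta_t$.

The identity $\beta(gg')=\beta(g)+g\beta(g')$ gives $\beta(Y_t)=\sum_{i<t}Y_i\beta(s_{i+1})$. By (ii), this is a martingale plus a term of norm at most $tT^{-2}$. Hence $\|\E\beta(Y_t)\|\le1/T$, and for every vector $u$ and every $s\in\Sigma$,
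\begin{align*}
\E\langle\beta(Y_t),u\rangle^2&\le2t\langle M_tu,u\rangle+2t^2T^{-4}\|u\|^2\le2t\langle R_tu,u\rangle,\\
\E\langle\beta(sY_t),u\rangle^2&\le4\|u\|^2+4t\langle sR_ts^{-1}u,u\rangle\le10t\langle R_tu,u\rangle.
\end{align*}
The vector $\sum_g(sp_t-p_t)(g)\beta(g)=\beta(s)+(s-1)\E\beta(Y_t)$ is within $2/T$ of $\beta(s)$. Factor $sp_t-p_t=(s\sqrt{p_t}-\sqrt{p_t})(s\sqrt{p_t}+\sqrt{p_t})$ pointwise and apply Cauchy--Schwarz. This gives
\[
|\langle\beta(s),u\rangle|\le\big(5\sqrt t\,h_t(s)+1\big)\langle R_tu,u\rangle^{1/2}.
\]
Therefore
\begin{equation}\label{eq:CR}
\tr(QR_t^{-1})=\sum_s\mu(s)\|R_t^{-1/2}\beta(s)\|^2\le300t\delta_t+2.
\end{equation}

\emph{Step 2: few large eigenvalues.}
Call $t\in[\theta^{-6},T)$ \emph{good} if $t\delta_t\le20d$. By (i), $\sum_{t<T}\delta_t\le d\log k$. So the sum of $1/t$ over the other $t$ in this range is at most $(\log k)/20$, and the sum over good $t$ is at least $(\log k)/20$. We may therefore choose good times $t_1<\dots<t_N$ with $t_{i+1}\ge2\theta^{-4}t_i$ and $N\ge c\log n/\ell$.

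For every $g\in G$ we have $\|g^{-1}R_t^{-1}g-R_t^{-1}\|\le\theta^{-2}\|gM_t-M_tg\|$. By \eqref{eq:inv}, replacing $Q$ by $\mathcal T^iQ$ in $\tr(QR_t^{-1})$ changes the trace by at most $\theta^{-2}\sqrt{2i/t}$. With $E=6003d$, we deduce from \eqref{eq:CR} that
\[
\tr(M_{t_i}R_{t_{i+1}}^{-1})\le E.
\]
Let $D=\lceil4E\rceil$. For positive semidefinite $Z$, let $\pi(Z)=\|\wedge^DZ\|$ be the product of its $D$ largest eigenvalues. Submultiplicativity and the AM--GM inequality give
\[
\pi(M_{t_i})\le\pi(R_{t_{i+1}})\,\pi\big(R_{t_{i+1}}^{-1/2}M_{t_i}R_{t_{i+1}}^{-1/2}\big)\le4^{-D}\pi(R_{t_{i+1}}).
\]
Suppose that every $M_{t_i}$ has $D$ eigenvalues that are at least $\theta$. Then $\pi(R_{t_i})\le2^D\pi(M_{t_i})$, and so $\theta^D\le\pi(M_{t_1})\le2^{-D(N-1)}$. This is false, as $\log(1/\theta)=O(\ell)$. Thus for some good $t$, fewer than $D$ eigenvalues of $M_t$ are at least $\theta$.

\emph{Step 3: the projection.}
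Since $\tr M_t\le1$, some open interval of length $\theta^2/2$ inside $[\theta,2\theta]$ contains no eigenvalue of $M_t$. Let $P$ be the spectral projection for the eigenvalues above this interval. Comparing matrix entries in an eigenbasis and using \eqref{eq:inv1}, we get
\[
\|sP-Ps\|_\HS\le2\theta^{-2}\|sM_t-M_ts\|_\HS\le4L\theta\le\eta.
\]
Finally, $1-P\le3\theta R_t^{-1}$ and $\mu(s)\ge1/(2L^2)$. So \eqref{eq:CR} gives $\|(1-P)\beta(s)\|^2\le6L^2\theta E\le\eta^2$.
\end{proof}

\subsection{Proving Proposition \ref{prop:growth}}

Write $|g|$ for word length with respect to $\Sigma$, and put $g^z=z^{-1}gz$ and $[g,g']=g^{-1}g'^{-1}gg'$. We first record a version of Milnor's lemma \cite{Mi}.

\begin{lem}\label{lem:Milnor}
If $g\ne1$ and $|g|\le L^4$, then the conjugates $g^y$ with $|y|\le L$ generate $G$.
\end{lem}

\begin{proof}
Let $H_i=\langle g^y:|y|\le i\rangle$. If $H_i=H_{i+1}$, then $H_i$ is normal, and so equals $G$. If instead $H_0<\dots<H_L$, choose conjugates $x_i=g^{y_i}\notin H_{i-1}$ with $|y_i|\le i$. The $2^L$ ordered subproducts of $x_1\cdots x_L$ are distinct and lie in $\Sigma^T\subseteq A^k$, a contradiction.
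\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
By Lemma \ref{lem:linear} and the cocycle identity, $|g|\le j$ implies
\[
\|\beta(g)\|\le2j,\qquad\|gP-Pg\|\le j\eta,\qquad\|(1-P)\beta(g)\|\le j^2\eta.
\]
Suppose that $\log|A|>C\ell d^2$, with $C$ large. The pairs $(PaP,P\beta(a))$ with $a\in A$ lie in a ball of radius $4L$ in a normed space of dimension $O(d^2)$. By a volume argument, two distinct elements $a,a'$ give pairs that differ by at most $\eta$ in each coordinate. Then $h_0=a^{-1}a'$ satisfies $\|(h_0-1)P\|\le5L\eta$ and $\|\beta(h_0)\|\le9L^2\eta$. For $|z|\le L^3$ it follows that
\begin{equation}\label{eq:conj}
\|\beta(h_0^z)\|=\|\beta(h_0)+(h_0-1)\beta(z)\|\le(9L^2+10L^4+2L^6)\eta\le1/L.
\end{equation}

Choose $I$ with $L\le2^I<2L$. By Lemma \ref{lem:Milnor} we can successively choose $h_{i+1}=[h_i,h_i^{y_i}]\ne1$ with $|y_i|\le L$, for $i<I$. The lemma applies because $|h_i|\le6L4^i\le L^4$.

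Let $\nu_i$ be the $2^i$-th convolution power of the uniform measure on $X$, and put $\omega_i(g)=\|(g-1)\nu_i\|_1$. This function is subadditive and invariant under inversion. Moreover, $\omega_i(g)<2$ implies $|g|\le12L2^i$. We claim that for $i\le I$,
\begin{equation}\label{eq:Gleason}
\omega_i(h_i^z)\le2^{-2^i-1}\qquad\text{whenever }|z|\le L^3-20L2^i.
\end{equation}
For $i=0$ this follows from \eqref{eq:conj} and Lemma \ref{lem:enlarge}(iii).

For the induction step, let $|z|\le L^3-40L2^i$, and put $g=h_i^z$ and $g'=h_i^{y_iz}$. The function $\phi=(g'-1)\nu_i$ has $\|\phi\|_1\le2^{-2^i-1}$. Hence $|g'|\le12L2^i$, and $\phi$ is supported on elements of length at most $18L2^i$. So
\[
\|(g-1)(g'-1)\nu_{i+1}\|_1=\Big\|\sum_w\phi(w)\,w(g^w-1)\nu_i\Big\|_1\le\big(2^{-2^i-1}\big)^2.
\]
The same holds with $g$ and $g'$ interchanged. Since
\[
g'g([g,g']-1)=(g-1)(g'-1)-(g'-1)(g-1),
\]
this proves \eqref{eq:Gleason}.

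The elements $h_I^y$ with $|y|\le L$ generate $G$. So there are at least $2^L$ distinct products of at most $2^L$ of them and their inverses. By \eqref{eq:Gleason}, each such product has $\omega_I\le1$, and therefore lies in $\Sigma^{24L^2}\subseteq A^k$. This contradicts $|A^k|<2^L$.
\end{proof}

\section{Proof of Theorem \ref{thm:rich}}\label{sec:rich}

Put $R_0=n^{20000\ell^2}$ and $\epsilon=1/(100\ell)$. Let $R$ be as in the theorem, with $C$ sufficiently large. Throughout this section we assume, for a contradiction, that $R$ is not rich.

\subsection{Orders and alternating sections}

\begin{lem}\label{lem:basic}
The following hold.
\begin{enumerate}[(i)]
\item For every nonempty $Y\subseteq B_{R/2}$ and every $j\ge1$, some $x\in[n]^j$ has $|Yx|\ge\frac12\min(|Y|,n^{j/3})$.
\item Every element of $B_{R/n^{14}}$ has order at most $n^{14}$.
\item No subgroup generated by elements of $B_{n^2R_0}$ maps onto $A_a$ or $S_a$ with $\log^2n\le a\le n^{2/3}$.
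\end{enumerate}
\end{lem}

\begin{proof}
(i) Distinct elements of $Y$ agree on fewer than $n^{2/3}$ points. So for independent uniform $g,g'\in Y$ and $x\in[n]^j$ we have $\Pr[gx=g'x]\le1/|Y|+n^{-j/3}$. For fixed $x$ this probability is at least $1/|Yx|$.

(ii) A permutation $g$ has at most $\sqrt{2n}$ distinct cycle lengths. So for some $i\le n$ the power $g^i$ fixes a set $\Phi$ of size at least $\sqrt{n/2}$. If $g$ has order greater than $n^{14}$, then the elements $g^{ij}$ with $0\le j\le n^{13}$ are distinct. This gives Definition \ref{defn:rich}(b) with $s=13$.

(iii) By Landau's theorem, $A_a$ has an element of order $\exp((1+o(1))\sqrt{a\log a})$, which exceeds $n^{14}$. It would have a preimage of length at most $3n^2R_0\diam(A_a)$. Since $\diam(A_a)\le n^{\frac23\Theta(n^{2/3})}$, this contradicts (ii).
\end{proof}

The next lemma is essentially known. Its proof combines Babai's splitting argument \cite{Ba} with the construction of alternating sections used in \cite{Py93,HS}.

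\begin{lem}\label{lem:upper}
We have $\log|B_{R_0}|\le\log^5n$.
\end{lem}

\begin{proof}
Suppose not, and put $A=B_{R_0}$ and $j=2\lceil\log^2n\rceil$. We claim that for every tuple $x$ of fewer than $j$ points, some point $y$ has $|(A^4\cap U_x)y|\ge0.9n$.

Otherwise the set $Z$ of pairs $(y,y')\in X_2$ with $y'\in(A^4\cap U_x)y$ has density at most $0.9$. By \eqref{eq:brute}, $A$ supports a $2$-uniform measure. Sample $\sigma_1,\dots,\sigma_t$ from it, where $t=\lceil30\log n\rceil$. By a union bound, we may assume that every pair in $X_2$ is sent outside $Z$ by some $\sigma_i$. As $|A|>n^{jt}$, some nonidentity $h\in A^2$ fixes all the tuples $\sigma_i^{-1}x$. Choose $y$ with $hy\ne y$. The elements $\sigma_ih\sigma_i^{-1}\in A^4\cap U_x$ show that $\sigma_i(y,hy)\in Z$ for all $i$. This contradiction proves the claim.

Applying the claim $j$ times gives $y\in X_j$ with $|A^{4j}y|\ge(0.9n)^j$. Hence some $j$-set has at least $0.9^jj!$ of its orderings in $A^{4j}y$. The elements of $A^{8j}$ preserving this set induce at least that many permutations of it. Fact \ref{fact:index} now contradicts Lemma \ref{lem:basic}(iii).
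\end{proof}

\subsection{Subgroups generated by short words}

\begin{lem}\label{lem:subgroup}
Let $H$ be generated by elements of $B_{R_0}$, and let $\Omega$ be an orbit of $H$ with $|\Omega|\ge n^{\epsilon/4}$. If $|H|$ is odd or $|\Omega|\le n^{2/3}$, then $\log|H|=O(\log^2n)$.
\end{lem}

\begin{proof}
We first show that the induced group $H^\Omega$ has no composition factor $A_a$ with $a>\log^2n$. Suppose it does. Then $|H|$ is even, so $a\le|\Omega|\le n^{2/3}$.

The kernel of the action on a system of minimal blocks is a subdirect product of normal subgroups of the primitive groups induced on those blocks. By induction, $A_a$ is therefore a composition factor of a primitive group $P$ induced by the stabilizer of some block $\Delta\subseteq\Omega$ on a system of sub-blocks.

If the socle of $P$ is abelian, then $|P|\le n^{1+\log_2n}<a!/2$, which is impossible. So the socle is $T^t$, with $T$ non-abelian simple and $t\le\log_2|\Delta|$, and $P/T^t\le\mathrm{Out}(T)\wr S_t$. As $\mathrm{Out}(T)$ is soluble and $t<a$, we have $T\cong A_a$. The normalizer of a simple factor maps onto $A_a$ or $S_a$. Its preimage in $H$ has index at most $t|\Omega|/|\Delta|\le n$, so by Schreier's lemma it is generated by elements of $B_{2nR_0}$. This contradicts Lemma \ref{lem:basic}(iii).

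By Theorem \ref{thm:EMST}, $H^\Omega$ has diameter $D\le n^{O(\ell^2)+7\Theta(\log^2n)}$. So the kernel $K=H\cap U_\Omega$ is generated by elements of $B_{3DR_0}$. Put $s=\lfloor\ell^{3/2}\rfloor$, and note that $|\Omega|^s\ge n^6$. If $|K|>n^s$, then the words of length at most $n^s$ in these generators give more than $n^s$ elements, and $R$ is rich. Hence $|K|\le n^s$, and
\[
H\subseteq B_{4Dn^sR_0}\subseteq B_{R/2}.
\]

Let $Y\le H$ be abelian of order at least $n$. By Lemma \ref{lem:basic}(i) it has an orbit $\Phi$ of size at least $n^{1/3}/2$. The pointwise stabilizer of $\Phi$ in $Y$ has index at most $n$. Since Definition \ref{defn:rich}(b) fails for $s=19$, we get $|Y|\le n^{20}$. Theorem \ref{thm:Pyber} completes the proof.
\end{proof}

\subsection{Counting involutions}

\begin{proof}[Proof of Theorem \ref{thm:rich}]
We have $(1+\epsilon)^{1000\ell^2}>\log^5n$. So by Lemma \ref{lem:upper} there is $r$ with $n^{\ell^2}\le r\le R_0/n^{18}$ such that $v=\log|B_r|$ satisfies
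\begin{equation}\label{eq:window}
|B_{rn^{18}}|\le e^{(1+\epsilon)v}.
\end{equation}
By Theorem \ref{thm:growth}, $\epsilon v\ge c\ell^2\log^2n$. Thus no subgroup of order at least $e^{\epsilon v}/n$ satisfies the hypotheses of Lemma \ref{lem:subgroup}.

\emph{Step 1: a short involution.}
By Lemma \ref{lem:basic}(i), some tuple of length $\lceil3v/\log n\rceil$ has at least $e^v/2$ images under $B_r$. Let $x$ be its shortest initial segment with $|B_rx|\ge e^{(1-\epsilon)v}$. Then $x$ has length at most $4v/\log n$, and $|B_rx|\le ne^{(1-\epsilon)v}$. By \eqref{eq:OS} and \eqref{eq:window},
\[
|B_{2r}\cap U_x|\ge e^{\epsilon v}/n,\qquad|B_{4r}\cap U_x|\le e^{2\epsilon v}.
\]
The group $\langle B_{2r}\cap U_x\rangle$ has an orbit of size at least $n^{1/3}/2$, by Lemma \ref{lem:basic}(i). So its order is even, by Lemma \ref{lem:subgroup}, and one of its elements interchanges two points. As there are at most $n^2$ ordered pairs, a word of length at most $n^2$ in its generators does the same. This word has even order, which is at most $n^{14}$. A power of it is an involution $\tau\in B_{rn^{16}}\cap U_x$.

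\emph{Step 2: its centralizer is small.}
Let $Y=B_{2r}\cap C_G(\tau)$, and suppose that $|Y|\ge e^{3\epsilon v}$. Then $|Yx|\ge e^{\epsilon v}$ by \eqref{eq:OS}. So some entry of $x$ has a $\langle Y\rangle$-orbit of size at least $n^{\epsilon/4}$. This orbit consists of fixed points of $\tau$, so its size is at most $n^{2/3}$. This contradicts Lemma \ref{lem:subgroup}. Hence the set $I=\{a\tau a^{-1}:a\in B_r\}$ has size at least $e^{(1-3\epsilon)v}$.

\emph{Step 3: an element with few conjugates.}
We have $I^2\subseteq B_{rn^{17}}$. By \eqref{eq:window}, some $g\ne1$ can be written as $\tau_1\tau_2$ with $\tau_1,\tau_2\in I$ in at least $\frac12e^{(1-7\epsilon)v}$ ways. Each such $\tau_1$ inverts $g$, so the product of any two of them centralizes $g$. Thus $|B_{rn^{17}}\cap C_G(g)|\ge\frac12e^{(1-7\epsilon)v}$. Now \eqref{eq:OS} and \eqref{eq:window} give
\begin{equation}\label{eq:class}
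|\{aga^{-1}:a\in B_{2r}\}|\le2e^{8\epsilon v}.
\end{equation}

\emph{Step 4: a few conjugates of $g$ have a large orbit.}
By \eqref{eq:brute}, $B_r$ supports a $4$-uniform measure. Sample $\sigma$ from it and put $g'=\sigma g\sigma^{-1}$. We claim that for fixed $w\ne1$ and $w'$,
\[
\Pr[g'w=w'g']=O(n^{-1/3}).
\]
Choose a point $p$ with $wp\ne p$. The equation implies $g'(wp)=w'(g'p)$. The law of the pair $(g'p,g'wp)$ depends only on the action of $\sigma$ on $4$-tuples, so up to a factor of $2$ we may take $\sigma$ uniform. Since $g$ has fewer than $n^{2/3}$ fixed points, this pair avoids $\{p,wp\}$ with probability $1-O(n^{-1/3})$. Given that it does, it is uniform among such pairs. The claim follows.

By a union bound, every set $Z$ with $|Z|\le n^{1/13}$ satisfies $|Zg'Z|=|Z|^2$ for some such $g'$. Iterate this, starting from $Z=\{1,g\}$. We obtain conjugates $g_1,\dots,g_t$ of $g$ by elements of $B_r$, with $t\le2\ell$, and a set $Z$ of more than $n^{1/13}$ elements, each a word of length at most $\log^2n$ in the $g_i$. By Lemma \ref{lem:basic}(i), for some point $p$ the set $\Phi=Zp$ has size at least $n^{1/13}/2$.

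By \eqref{eq:OS} and \eqref{eq:class}, the number of elements of $B_{2r}$ that fix $p$ and centralize every $g_i$ is at least
\[
\frac{e^v}{n(2e^{8\epsilon v})^{2\ell}}\ge e^{v/2}>n^{80}.
\]
All of them fix $\Phi$ pointwise. So Definition \ref{defn:rich}(b) holds with $s=80$, and $R$ is rich after all.
\end{proof}

\section{Proof of Theorem \ref{thm:filling}}\label{sec:filling}

In this section functions are real valued, and norms are taken with respect to uniform probability measures.

\subsection{From size to uniformity}

\begin{lem}\label{lem:amplify}
Let $b,m,j,M$ be positive integers with $4b\le m\le j$ and $j+b\le M\le4n/5$, and suppose that
\[
\Big(\frac j{M-b}\Big)^m\le n^{-80b}.
\]
Suppose also that $r\ge\rho(m)$, that $|B_r|\ge n^{M+b}$, and that every nonidentity element of $B_{2r}$ moves at least $n/2$ points. Then $\rho(j)\le Cr(j/b)\log n$.
\end{lem}

\begin{proof}
Let $\mu$ be an $m$-uniform measure on $B_r$. Let $\sigma\sim\mu$, let $a$ be an independent uniform element of $B_r$, and let $\nu$ be the law of $a\sigma^{-1}$. The hypotheses give $80b\log n\le m\log(n/m)\le n$, so $b=o(n)$.

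Fix $i$ with $m<i\le j$. Write elements of $X_i$ as $z=(u,y)$, where $y$ consists of the last $b$ entries. For a function $f$ on $X_i$, the function $f_u=f(u,\cdot)$ is defined on the $b$-tuples from the complement of $u$. This complement has $N=n-i+b\ge n/5$ points. By Young's rule, the $S_N$-constituents of the space of such functions have first row of length at least $N-b$. Those with a longer first row already occur on $(b-1)$-tuples.

Let $W$ be the space of all $f$ such that each $f_u$ lies in the sum of the constituents with first row of length exactly $N-b$. This space is $S_n$-invariant, and is closed under multiplication by functions of $u$. Inducing from $S_N$ to $S_n$ shows that every constituent of $W^\perp$ occurs in $L^2(X_{i-1})$. The main step is to prove that
\begin{equation}\label{eq:contract}
\|\nu f\|_2^2\le e^{-cb}\|f\|_2^2+2n^{-14b}\|f\|_\infty^2\qquad(f\in W).
\end{equation}

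\emph{Step 1: Cauchy--Schwarz.}
Independently of $a$ and $\sigma$, choose a uniform $M$-set $\Delta$, then a uniform $(i-b)$-tuple $u$ inside $\Delta$, and then a uniform $b$-tuple $y$ disjoint from $u$. The tuple $z=(u,y)$ is uniform in $X_i$, and $\nu f(az)=\E[f(\sigma z)\mid az]$.

We condition further, on $\Delta$, $u$, $\sigma$, $a|_\Delta$ and $ay$. These determine $az$. Given them, $a$ is uniform among the elements of $B_r$ with the given restriction to $\Delta$. Let $a'$ be an independent element of that class, and put $h=a'^{-1}a$. By Jensen's inequality,
\begin{equation}\label{eq:CS}
\|\nu f\|_2^2\le\E\,f(\sigma z)f(\sigma hz).
\end{equation}
Here $h\in B_{2r}$ fixes $\Delta$ pointwise, and is independent of $(u,y)$ given $\Delta$. There are at most $n^M$ classes, so $\Pr[h=1]\le n^M/|B_r|\le n^{-b}$.

\emph{Step 2: replacing $\sigma$ by a uniform permutation.}
Put $w=(y,hy)\in[n]^{2b}$ and $\Delta'=\Delta\setminus y$. The set $\Delta'$ is disjoint from $w$. Given $(\Delta',w)$, the tuple $u$ is uniform inside $\Delta'$. So the right hand side of \eqref{eq:CS} equals $\E F(\sigma\Delta',\sigma w)$, where
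\[
F(\Delta',(y,y'))=\E_{u\subseteq\Delta'}f(u,y)f(u,y').
\]
The $S_n$-orbit $\mathcal O$ of $(\Delta',w)$ is determined by $M'=|\Delta'|\in[M-b,M]$ and the pattern of equalities in $w$. So there are at most $n^{3b}$ possible orbits, and $A_n$ is transitive on each of them. We have $|\mathcal O|\le\binom n{M'}n^{2b}$, while any given $M'$-set lies in $\Delta$ with probability $\binom M{M'}/\binom n{M'}$. Hence $(\Delta',w)$ takes each value in $\mathcal O$ with probability at most $n^{3b}/|\mathcal O|$.

On $\mathcal O$ write $F=F_0+F_1$, where for each $w$ the function $F_0(\cdot,w)$ is the projection of $F(\cdot,w)$ to degree at most $m-2b$. By Fact \ref{fact:Johnson},
\[
\|F_1\|_2\le\Big(\frac j{M-b}\Big)^{m/4}\|f\|_\infty^2\le n^{-20b}\|f\|_\infty^2.
\]
The function $F_0$ is a sum of functions, each invariant under the pointwise stabilizer of some $m$ points. So its constituents occur in $L^2(X_m)$, and $\|\mu F_0-\E F\|_2\le n^{-100m}\|f\|_\infty^2$.

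Summing over the orbits, we see that replacing $\sigma$ by a uniform element of $S_n$ changes the right hand side of \eqref{eq:CS} by at most $2n^{-14b}\|f\|_\infty^2$.

\emph{Step 3: the character bound.}
Let $\sigma$ be uniform in $S_n$, and fix $h$ and $u$. The expectation in \eqref{eq:CS} becomes $\E_{u'}\langle f_{u'},K_hf_{u'}\rangle$. Here $K_h$ averages over those permutations of the complement of $u'$ that have the cycle type of $h$ on the complement of $u$. On each constituent it acts as a character ratio. If $h\ne1$, Theorem \ref{thm:Roichman} bounds the relevant ratios by $(1-b/N)^{cn/2}\le e^{-cb/2}$. As $\Pr[h=1]\le n^{-b}$, we obtain \eqref{eq:contract}.

\emph{Step 4: unbounded functions.}
The operator $\nu$ preserves $W$ and does not increase $\|\cdot\|_\infty$. Let $\nu'=\nu^{*t}$, where $t=\lceil C\log n\rceil$. Iterating \eqref{eq:contract} gives $\|\nu'f\|_2\le n^{-6b}\|f\|_\infty$ for $f\in W$.

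Now let $f\in W$ have $\|f\|_2=1$. Write $f=f'+f''$, where $f'$ is the part on which $\|f_u\|_2\le n^{3b}$. Then $f'\in W$ and $\|f'\|_\infty\le n^{3.5b}$, so $\|\nu'f'\|_2\le n^{-2.5b}$. The function $\phi(u)=\|f''_u\|_2$ on $X_{i-b}$ has $\|\phi\|_2\le1$ and $\E\phi\le n^{-3b}$. By the triangle inequality in each fibre,
\[
\|\nu'f''\|_2\le\|\nu'\phi\|_2\le n^{-3b}+\lambda_{i-b}(\nu').
\]
Together with the description of $W^\perp$, this gives
\[
\lambda_i(\nu')\le\lambda_{i-1}(\nu')+2n^{-2.5b}.
\]
Since $\lambda_m(\nu')\le n^{-100m}$, summing over $i$ yields $\lambda_j(\nu')\le n^{-b}$. The lemma follows from \eqref{eq:power}.
\end{proof}

\subsection{From transitivity to size}

\begin{lem}\label{lem:gain}
Let $B_r$ be $m$-transitive, where $m\le n/2$. Suppose that $h_1,\dots,h_t\in B_r$ have at least $F\ge m$ common fixed points, and that at least $m$ points lie in orbits of $\langle h_1,\dots,h_t\rangle$ of length at least $q$. Then
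\[
|B_{4r}|\ge(n/2)^m\big((F/e)^mn^{-m/q-1}\big)^{1/t}.
\]
\end{lem}

\begin{proof}
Choose $z\in X_m$ meeting at most $m/q+1$ orbits. For $a\in B_r$, the image $az$ is determined by the conjugate tuple $(ah_ia^{-1})_i$ and the image of one point from each of these orbits. So there are at least $|X_m|n^{-m/q-1}$ distinct conjugate tuples.

Each conjugate tuple fixes at least $(F/e)^m$ elements of $X_m$. Hence some $x\in X_m$ is fixed by at least $(F/e)^mn^{-m/q-1}$ of them, and these all lie in $(B_{3r}\cap U_x)^t$. Now apply \eqref{eq:OS}, with $|B_rx|=|X_m|\ge(n/2)^m$.
\end{proof}

\subsection{A second moment argument for short tuples}

For small $m$, Lemma \ref{lem:amplify} needs more elements than Lemma \ref{lem:gain} provides. In this range we use richness directly.

\begin{lem}\label{lem:direct}
Suppose that $r/2$ is rich, that $2\ell^{3/2}\le m\le2\log n$, and that $r\ge\rho(m)$. Then $B_{6r}$ is $(m+1)$-transitive.
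\end{lem}

\begin{proof}
In case (b) of Definition \ref{defn:rich}, take the given $\Phi$ and $s$, noting that $s\ge6$. In case (a), let $\Phi$ be the fixed set of the given element, and let $s=18$.

Fix an $(m-2s)$-tuple $x$ inside $\Phi$. Put $\Omega=[n]\setminus x$, $\Phi_0=\Phi\setminus x$ and $\delta=|\Phi_0|/|\Omega|$. Note that $|\Phi|$ exceeds any fixed power of $\log n$, and that $s^{O(s)}=n^{o(1)}$.

Let $\mathcal U$ be the set of $(s+2)$-tuples $(u',y,y')$ of distinct points of $\Omega$ such that some $h\in B_r\cap U_\Phi$ fixes the $s$-tuple $u'$ and sends $y$ to $y'$. In case (b), every $u'$ extends to an element of $\mathcal U$, by the pigeonhole principle. In case (a), every $u'$ inside $\Phi_0$ does. So $\mathcal U$ has density at least $n^{-2}$ or $n^{-2}(\delta/2)^s$ respectively. In both cases its density exceeds $n^3|\Phi|^{-s}$.

Take any element of $X_{m+2}$, and write it as $(x_0,v_0,u_0)$, with parts of lengths $m-2s$, $s$ and $s+2$. We shall find $g\in B_{2r}$ such that
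\begin{equation}\label{eq:target}
gx_0=x,\qquad gv_0\subseteq\Phi_0,\qquad gu_0\in\mathcal U.
\end{equation}
Then a conjugate $g^{-1}hg\in B_{5r}$ fixes the first $m$ entries of the tuple and sends entry $m+1$ to entry $m+2$. Since $B_r$ is $m$-transitive, this will prove the lemma.

Let $\mu$ be an $m$-uniform measure on $B_r$. For an $(s+2)$-tuple $u$ in $\Omega$, let $\phi_u$ be the law of $\sigma_1v_0$, where $\sigma_1\sim\mu$ is conditioned on $\sigma_1(x_0,u_0)=(x,u)$. Let $\psi$ be $\phi_u$ minus the uniform measure on the $s$-tuples in $\Omega\setminus u$. The marginals of $\phi_u$ on any $s-2$ coordinates are uniform, up to relative error $O(n^{-99m})$.

Let $\sigma\sim\mu$ be conditioned on $\sigma x=x$, and put
\[
Z=\sum_v\psi(v)1[\sigma v\subseteq\Phi_0].
\]
As $\sigma$ is uniform on $2s$-tuples in $\Omega$ up to the same error,
\[
\E Z^2=\sum_{v,v'}\psi(v)\psi(v')P(|v\cap v'|)+O(n^{-99m}).
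\]
Here $P(e)\le\delta^s$ is the probability that a uniform $(2s-e)$-subset of $\Omega$ lies in $\Phi_0$.

For $0\le e\le s$ write $P(e)=\sum_{i=0}^sa_i\binom ei$. The $a_i$ are finite differences of $P$, so $|a_i|\le2^s\delta^s$. For fixed $v'$, the function $\binom{|v\cap v'|}i$ is a sum of $\binom si$ indicators, each depending on $i$ coordinates of $v$. So the terms with $i\le s-2$ contribute $O(n^{-98m})$. The remaining terms require $|v\cap v'|\ge s-1$. For fixed $v'$, the set of such $v$ has $|\psi|$-mass at most $s^{O(s)}n^{2-s}$. Therefore
\[
\E Z^2\le s^{O(s)}\delta^sn^{2-s}.
\]

Call $u$ \emph{bad} for $\sigma$ if no $v$ in the support of $\phi_u$ has $\sigma v\subseteq\Phi_0$. In that case $|Z|\ge(\delta/2)^s$. So each $u$ is bad with probability at most $s^{O(s)}n^2(\delta n)^{-s}\le n^3|\Phi|^{-s}$. Fix $\sigma$ for which the proportion of bad $u$ is at most $n^3|\Phi|^{-s}$. Then some $u\in\sigma^{-1}\mathcal U$ is not bad. For a suitable $\sigma_1$, the element $g=\sigma\sigma_1$ satisfies \eqref{eq:target}.
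\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm:filling}]
Replacing $r$ by $rn^{\ell^2}$, we may assume that $r\ge n^{\ell^2}$ and that $r/n$ is rich. By Theorem \ref{thm:support}, it is enough to find a nonidentity element of length $rn^{O(\ell^2)}$ that fixes at least $2n/5$ points. Suppose that there is none in $B_{rn^{C_2\ell^2}}$, where $C_2$ is large. All radii below are $rn^{O(\ell^2)}$, with an implied constant independent of $C_2$, so this assumption applies to them.

Put $r_m=\max(r,\rho(m))$.

\emph{Stage 1: reaching $m_1=\lceil\ell^{5/2}\log n\rceil$.}
Start with $m_0=\lceil2\ell^{3/2}\rceil$, for which $r_{m_0}=r$ by \eqref{eq:brute}. Given $m_0\le m\le\lceil\log n\rceil$, put
\[
M=\lceil m_1n^{80/m}\rceil+1,\qquad t=\lceil10(M+1)\log n\rceil.
\]
If $|B_{6tr_m}|\ge n^{M+1}$, then Lemma \ref{lem:amplify} with $b=1$ and $j=m_1$ gives
\[
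r_{m_1}\le r_mn^{80/m}\log^6n.
\]
Otherwise $|B_{6tr_m}|\le e^{t/10}$, and Lemmas \ref{lem:direct} and \ref{lem:Folner} give the same bound for $r_{m+1}$.

When $m=\lceil\log n\rceil$ we have $M=O(m_1)$, so the first alternative holds by Theorem \ref{thm:growth}. Hence
\[
r_{m_1}\le r\prod_{m\le\lceil\log n\rceil}\big(n^{80/m}\log^6n\big)=rn^{O(\ell)}.
\]

\emph{Stage 2: a lower bound for the size.}
For $m_1\le m\le n/2$ put
\[
\gamma=\begin{cases}\ell^{-2}&\text{if }m\le\log^3n,\\ \log m/(10\log n)&\text{otherwise.}\end{cases}
\]
We claim that
\begin{equation}\label{eq:size}
|B_{4r_m}|\ge n^{(1+4\gamma)m}.
\end{equation}

Suppose first that $m\le\log^3n$. If some nonidentity element of $B_r$ fixes at least $n^{2/3}$ points, then \eqref{eq:size} follows from Lemma \ref{lem:gain} with $t=1$ and $q=2$.

Otherwise Definition \ref{defn:rich}(b) holds for $r/n$, with some $\Phi$ and $s$. Put $t=\lceil\log_2s\rceil$. Since $|B_{r/n}\cap U_\Phi|>4^t$, we can greedily choose $h_1,\dots,h_t$ in this set whose $2^t$ ordered subproducts are distinct. Any two subproducts agree on fewer than $n^{2/3}$ points. So all but $4^tn^{2/3}$ points lie in orbits of length at least $s$. Lemma \ref{lem:gain}, with $F=|\Phi|\ge n^{6/s}$ and $q=s$, gives $|B_{4r_m}|\ge(n/2)^mn^{4m/(st)}$. As $st=o(\ell^2)$, this implies \eqref{eq:size}.

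Now suppose that $m>\log^3n$. Choose a prime $p$ with $\log n\le p\le2\log n$. By $m$-transitivity, some $h\in B_{r_m}$ has a $p$-cycle and fixes at least $m'=m-p$ points. Let $k\le3^p\le n^3$ be the least common multiple of $1,\dots,p-1$. Then $h^k\ne1$, so $h^k$ moves at least $3n/5$ points. All of these lie in cycles of $h$ of length at least $p$. Lemma \ref{lem:gain}, applied to $m'$ with $F=m'$, $t=1$ and $q=p$, gives
\[
\log|B_{4r_m}|\ge m'(\log n+\log m'-3)-\log n\ge m\log n+\tfrac12m\log m.
\]
This proves \eqref{eq:size}.

\emph{Stage 3: iteration.}
In both ranges we have $1/\log n\le\gamma\le1/10$ and $\gamma m\ge\ell^{1/2}\log n$. Put
\[
j=\lceil(1+\gamma)m\rceil,\qquad b=\Big\lfloor\frac{\gamma m}{80\log n}\Big\rfloor,\qquad M=\lceil(1+3\gamma)m\rceil+b.
\]
Then $b\ge1$, $M+b\le(1+4\gamma)m\le4n/5$ and $j/(M-b)\le1-\gamma$. By \eqref{eq:size}, Lemma \ref{lem:amplify} applies with radius $4r_m$. It gives $r_j\le r_m\log^4n$.

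Starting from $m=m_1$, repeatedly replace $m$ by $j$. After $O(\ell^3)$ steps we have $m>\log^3n$. From then on, each step multiplies $\log m$ by at least $1+1/(20\log n)$. So after $O(\ell\log n)$ steps in all, we reach $m>n/2$ with
\[
r_m\le rn^{O(\ell)}(\log n)^{O(\ell\log n)}=rn^{O(\ell^2)}.
\]
The set $B_{r_m}$ is $m$-transitive, so it contains a nonidentity element fixing $m-1\ge2n/5$ points. This contradiction completes the proof.
\end{proof}

\end{document}
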